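\documentclass{amsart}

\usepackage{amssymb}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cP}{{\mathcal P}}

\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}

\begin{document}

\title[Cartesian squares of linearly recurrent systems]
{Linearly recurrent systems whose Cartesian square is not loosely Bernoulli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary: 37A20; Secondary: 37B10, 37E05}
\keywords{linearly recurrent systems, Chacon's map, eigenfunctions,
Kakutani equivalence}

\begin{abstract}
Linearly recurrent systems are loosely Bernoulli, and when they have no
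nontrivial eigenvalue their Cartesian square is ergodic. It has long been
asked, already for Chacon's map, whether the square is again loosely
Bernoulli. We prove that the square of Chacon's map is not. The same holds
for every weakly mixing, non-rigid rank one system with bounded parameters,
and for a large family of linearly recurrent three-interval exchanges.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,T,\mu)$ be an ergodic system. Every eigenfunction $f$ gives an
invariant function $f\otimes\bar f$ of the Cartesian square $T\times T$, and
the square is ergodic exactly when all eigenfunctions are constant. Suppose
that $T$ comes from a group rotation by a change of time which destroys all
the eigenfunctions. Does the square keep a trace of them, or is it again a
change of time of a rotation? In the second case it is called loosely
Bernoulli.

We study this question for linearly recurrent systems. Cortez, Durand, Host
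and Maass \cite{CDHM} related their eigenvalues to the heights of
Kakutani--Rokhlin towers, and a full characterization was obtained in
\cite{BDM}. These systems have finite rank and are therefore loosely
Bernoulli \cite{ORW,Fer}. They are weakly mixing as soon as two heights differ
by one at infinitely many levels \cite[Corollary 9]{CDHM}. The basic instances
of this mechanism are Chacon's map \cite{Ch} and three-interval exchanges.
Their self-joinings are known \cite{JRS,FHZ}, but the nature of their square
is not. For Chacon's map the question is an old one, and to our knowledge it
has remained open. Outside the linearly recurrent class both answers occur.
The square is not loosely Bernoulli for a rank one map built for this purpose
in \cite{ORW}, nor for horocycle flows \cite{Ra}. Products of two different
Kochergin flows or staircase maps are treated in \cite{KW,KR}. On the other
hand, a method of Katok gives weakly mixing maps with a loosely Bernoulli
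square \cite{Ka2,GK}.

We prove that the square of Chacon's map is not loosely Bernoulli. More
generally this holds for every weakly mixing rank one system with bounded
parameters which is not rigid. It also holds for the three-interval exchange
induced on $[0,\beta)$ by a badly approximable rotation $\alpha$, provided
that $2\beta$ is badly approximable by the multiples of $\alpha$. We do not
settle the question for all linearly recurrent systems.

In these systems two orbits drift apart only logarithmically, so arguments
based on polynomial divergence, as in \cite{Ra}, are not available. We use
instead the eigenfunctions of the underlying rotation. They assign to two
orbits of $T\times T$ a mismatch, which must be small wherever the two orbits
are matched. Read from large to small scales, the mismatch is almost a
martingale. This martingale has variance at the scales where the digits of
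the mismatch are nontrivial. In return, variance up to the scale of index
$2^{m/2}$ forces many of the first $m$ digits to be nontrivial. A descending
induction then shows that the mismatch is rarely small. Replacing a matching
by a Lipschitz change of time is classical \cite{Ra}, and martingales of local
averages are familiar from the theory of Bloch functions \cite{Ma}. That a
martingale with variance bounded below misses a given target, up to a
polynomially small probability, is also known \cite{GPZ,AZ}. We prove a
version with the explicit dependence on the variance that the induction needs.

Section~\ref{sec:def} introduces the notion of a clock, which describes the
change of time, and gives its first properties. In Section~\ref{sec:main} we
show that three conditions on a clock prevent the square from being loosely
Bernoulli (Theorem~\ref{th:main}). Section~\ref{sec:examples} checks these
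conditions for the two families above. The last section lists the cases that
remain open.

\section{Definitions and background}
\label{sec:def}

\subsection{Loosely Bernoulli systems}

All systems are invertible and preserve a probability measure. A minimal
subshift is \emph{linearly recurrent} if, for some constant $C$, each of its
words of length $n$ occurs in each of its words of length $Cn$.

Let $(Z,S,\nu)$ be a system with a finite measurable partition. For
$z,z'\in Z$ and $L\geq1$, let $r$ be the largest integer for which there are
\begin{equation}
\label{eq:matching}
0\leq k_1<\dots<k_r<L\quad\text{and}\quad 0\leq k'_1<\dots<k'_r<L
\end{equation}
such that $S^{k_i}z$ and $S^{k_i'}z'$ lie in the same atom for every $i$. One
puts $\bar f_L(z,z')=1-r/L$. An ergodic system of zero entropy is
\emph{loosely Bernoulli} if, for every finite partition, every $\delta>0$ and
every large $L$, some set of measure greater than $1-\delta$ has
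$\bar f_L$-diameter less than $\delta$. We only use this definition. For a
nonatomic measure it is equivalent to Kakutani equivalence with an irrational
rotation \cite{Fe,Ka1,ORW}.

An \emph{$\eps$-time change} is a map $\varphi:\RR\to\RR$ such that
$\varphi-\mathrm{id}$ is $\eps$-Lipschitz. We always take $0<\eps<1/2$, so
that $\varphi$ is an increasing homeomorphism.

\begin{lemma}
\label{lem:timechange}
Consider two sequences as in \eqref{eq:matching} with $r\geq(1-\eps/10)L$.
There is an $\eps$-time change $\varphi$ with $|\varphi-\mathrm{id}|\leq L$
such that, for at least $L/2$ indices $i$, we have $\varphi(k_i+t)=k_i'+t$
for all $t\in[0,1]$.
\end{lemma}

\begin{proof}
Put $c_i=k_i'-k_i$. Then $\sum_i|c_{i+1}-c_i|\leq2(L-r)\leq\eps L/5$. Discard
the index $i$ if there is $j>i$ with
$\sum_{i\leq l<j}|c_{l+1}-c_l|>\eps(j-i)/2$. By the one-sided maximal
inequality at most $2L/5$ indices are discarded, so at least $L/2$ remain.
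For two remaining indices $i<j$ we have $|c_j-c_i|\leq\eps(k_j-k_i)/2$. This
gives $c_j=c_i$ if $k_j=k_i+1$, and $|c_j-c_i|\leq\eps(k_j-k_i-1)$ otherwise.
We let $\varphi-\mathrm{id}$ be equal to $c_i$ on $[k_i,k_i+1]$ for the
remaining indices, affine in between, and constant near $\pm\infty$.
\end{proof}

\subsection{Clocks}

A \emph{clock} on $(X,T,\mu)$ consists of a compact metrizable abelian group
$G$, an element $\alpha\in G$, a measurable map $g:X\to G$ and a bounded
measurable map $v:X\to\{0,1,2,\dots\}$ with the following two properties.
First,
$$
g(Tx)=g(x)+v(x)\alpha .
$$
Second, the image of $\mu$ by $g$ has a bounded density with respect to the
Haar measure $m_G$. For $x\in X$ we define $u_x:\RR\to\ZZ$ by
$$
u_x(0)=0,\qquad u_x(k+1)-u_x(k)=v(T^kx)\ \ (k\in\ZZ),\qquad
u_x(t)=u_x(\lfloor t\rfloor).
$$
Thus $g(T^kx)=g(x)+u_x(k)\alpha$. We write $\|\cdot\|$ for the distance to $0$
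in $\RR/\ZZ$.

\begin{defi}
A clock is \emph{admissible} if there are a real number $\ell>0$, an integer
$Q\geq2$, integers $1=N_0<N_1<\cdots$ and continuous homomorphisms
$\chi_n:G\to\RR/\ZZ$, $n\geq1$, with the following properties.

\medskip

{\bf (C1)} For $n\geq1$ we have $2\leq N_n/N_{n-1}\leq Q$ and
$Q^{-1}\leq N_n\|\chi_n(\alpha)\|\leq Q$.

\medskip

{\bf (C2)} For all $x\in X$, $t\in\RR$ and $n\geq0$ we have
$|u_x(t+\ell N_n)-u_x(t)-N_n|\leq Q$.

\medskip

{\bf (C3)} For every $\eta>0$ there is $K$ such that the following holds for
all large $n$. If $x_1,\dots,x_4\in X$ satisfy
$$
\bigl\|\chi_n\bigl(g(x_1)-g(x_2)-g(x_3)+g(x_4)\bigr)\bigr\|>\eta ,
$$
then there are an interval $J\subset[0,N_{n+K}]$ of length $N_{n-K}$, an index
$m\leq n+K$ and integers $r_1,\dots,r_4$ with $r_1-r_2-r_3+r_4\neq0$ and
$$
u_{x_i}(t+r_i)=u_{x_i}(t)+N_m\qquad(t\in J,\ 1\leq i\leq4).
$$
\end{defi}

The functions $\exp(2i\pi\chi_n\circ g)$ are eigenfunctions of the rotation,
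and they are almost invariant under $T$. Condition (C2) is an inequality of
Denjoy--Koksma type. Condition (C3) says that when four orbits are out of
phase, their return times do not stay balanced.

From now on the letters $c$ and $C$ denote positive constants which depend
only on the clock and may change from line to line.

\subsection{The discrepancy of a clock}

We put $F_x(t)=u_x(t)-t/\ell$, and we write $\langle F\rangle_I$ for the mean
of a function $F$ on an interval $I$. The next lemma does not use (C3).

\begin{lemma}
\label{lem:bloch}
For every $x\in X$ the function $F=F_x$ has the following properties.
\begin{enumerate}
\item $|F(t)-F(s)|\leq C\log(2+|t-s|)$ for all $s,t$.
\item If $I'\subset I$, then
$|\langle F\rangle_{I'}-\langle F\rangle_I|\leq C\bigl(1+\log(|I|/|I'|)\bigr)$.
\item If $0<\theta\leq1/4$ and the endpoints of $I'$ are within $\theta|I|$ of
those of $I$, then $|\langle F\rangle_{I'}-\langle F\rangle_I|\leq C\sqrt\theta$.
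\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Phi_n(t)$ be the mean of $F$ on $[t,t+\ell N_n]$. By (C2), $\Phi_n$ is
Lipschitz with constant $Q/(\ell N_n)$. By Fubini's theorem, the mean of
$\Phi_n$ on $[t,t+\ell N_{n+1}]$ equals the mean of $\Phi_{n+1}$ on
$[t,t+\ell N_n]$. Hence $|\Phi_{n+1}-\Phi_n|\leq C$. Since $v$ is bounded, we
also have $|\Phi_0-F|\leq C$. So for $j\leq n$ and $|s-t|\leq\ell N_{n+1}$,
\begin{equation}
\label{eq:phi}
|\Phi_j(s)-\Phi_n(t)|\leq C(1+n-j),\qquad |F(s)-\Phi_n(t)|\leq C(1+n).
\end{equation}
This gives (1).

Let $I$ have left endpoint $t$, with $\ell N_n\leq|I|<\ell N_{n+1}$. Cut $I$
greedily into at most $Q$ intervals of each length $\ell N_j$, $j\leq n$, and
a remainder shorter than $\ell$. An interval of length $\ell N_j$ has relative
length at most $2^{j-n}$. Thus \eqref{eq:phi} gives
$|\langle F\rangle_I-\Phi_n(t)|\leq C$. Applying this to $I$ and $I'$, and
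using \eqref{eq:phi} again, we get (2) when $|I'|\geq\ell$. When $|I'|<\ell$,
(2) follows from (1).

For (3), note that $I'$ differs from $I$ by two intervals of length at most
$\theta|I|$. We apply (2) inside the interval with the same center as $I$ and
three times its length. It shows that the integral of $F-\langle F\rangle_I$
over each of these two intervals has modulus at most $C\sqrt\theta\,|I|$.
\end{proof}

By (C2) and Lemma~\ref{lem:bloch}(1), the integers in (C3) satisfy
\begin{equation}
\label{eq:r}
|r_i-\ell N_m|\leq C .
\end{equation}

\section{A condition for the square not to be loosely Bernoulli}
\label{sec:main}

In this section $(X,T,\mu)$ has an admissible clock. We fix
$\eta=1/(10Q^3)$ and the corresponding $K$ of (C3). A level $n\geq1$ is
\emph{resonant} for $\gamma\in G$ if $\|\chi_n(\gamma)\|\leq2\eta$.

Let $\kappa>0$ be a small number, to be chosen at the end, and let
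$A=\lceil\kappa^{-2}\rceil$. The constants $c,C$ do not depend on $\kappa$.
For $b\geq1$, let $\cB_b$ be the set of $\gamma\in G$ for which fewer than
$\kappa A^b$ of the levels $A^{b-1}<n\leq A^b$ are non-resonant. We first show
that this set is thin. Put
$$
\vartheta=2\kappa\log\frac{3Q}{2\kappa}.
$$

\begin{lemma}
\label{lem:count}
Let $m=A^b$ and $\gamma\in G$. Any interval of length $N_m$ contains at most
$Ce^{\vartheta m}$ integers $z$ with $\gamma+z\alpha\in\cB_b$. Moreover
$m_G(\cB_b)\leq Ce^{\vartheta m}2^{-m}$.
\end{lemma}

\begin{proof}
Put $l_n=4\eta QN_n$. By (C1), the integers $z$ such that $n$ is resonant for
$\gamma+z\alpha$ lie in a union of intervals of length at most $l_n$,
separated by gaps of length at least $N_n/(2Q)$. These gaps are longer than
$l_{n+1}$. So the integers with this property in an interval of length
$l_{n+1}$ lie in a single interval of length $l_n$. Without any condition, an
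interval of length $l_{n+1}$ is covered by $Q$ intervals of length $l_n$.

An interval of length $N_m$ is covered by $C$ intervals of length $l_{m+1}$,
and $l_1<1$. Descending from $n=m$ to $n=1$, we see that it contains at most
$CQ^{\#S}$ integers for which the set of non-resonant levels in
$\{1,\dots,m\}$ is a given set $S$. If $\gamma+z\alpha\in\cB_b$, then
$\#S\leq\kappa m+m/A\leq2\kappa m$. The first claim follows from
$\sum_{i\leq2\kappa m}\binom miQ^i\leq e^{\vartheta m}$. The second follows by
integrating over $\gamma$, since $N_m\geq2^m$.
\end{proof}

We now fix four points $x,y,x',y'$ and an $\eps$-time change $\varphi$. All
estimates are uniform in these data. We put
$$
w=u_y-u_x=F_y-F_x,\qquad w'=u_{y'}-u_{x'}=F_{y'}-F_{x'},\qquad
\Delta(t)=w(t)-w'(\varphi(t)),
$$
and $\gamma=g(y)-g(x)-g(y')+g(x')$. The \emph{mismatch} at time $t$ is
$\Gamma(t)=\gamma+\Delta(t)\alpha$. With $k=\lfloor t\rfloor$ and
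$k'=\lfloor\varphi(t)\rfloor$ it is given by
\begin{equation}
\label{eq:mismatch}
\Gamma(t)=g(T^ky)-g(T^kx)-g(T^{k'}y')+g(T^{k'}x').
\end{equation}
For an interval $I$ we define
$$
a(I)=\langle w\rangle_I-\langle w'\rangle_{\varphi(I)},\qquad
H(I)=|\varphi(I)|/|I| .
$$
Each of the two terms of $a(I)$ is averaged in its own time, so that
Lemma~\ref{lem:bloch} applies to both.

Let $\cD_n$ be the partition of $\RR$ into dyadic intervals whose length is
the largest power of $2$ not exceeding $N_n$. Each interval of $\cD_n$ is the
union of at most $2Q$ intervals of $\cD_{n-1}$. Let $a_n$ and $H_n$ be the
functions equal to $a(I)$ and $H(I)$ on each $I\in\cD_n$. By
Lemma~\ref{lem:bloch},
\begin{equation}
\label{eq:bounds}
|a_{n-1}-a_n|\leq C,\qquad|\Delta-a_n|\leq C(n+1).
\end{equation}
An interval $I\in\cD_m$ with the normalized Lebesgue measure is a probability
space, with filtration $\cD_m,\cD_{m-1},\dots$. The sequence $a_m,a_{m-1},\dots$
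is close to a martingale. Its drift is
$$
d_n=\EE[a_{n-1}\mid\cD_n]-a_n .
$$

\begin{lemma}
\label{lem:drift}
We have $|d_n|\leq C\eps$. On every $I\in\cD_m$ we have
$\sum_{n=1}^m\EE\,d_n^2\leq C\eps^2$.
\end{lemma}

\begin{proof}
If an interval $U$ is cut into intervals $U_j$, then
\begin{equation}
\label{eq:cut}
\sum_j\frac{|U_j|}{|U|}a(U_j)-a(U)
=\sum_j\frac{|U_j|}{|U|}\,\frac{H(U_j)-H(U)}{H(U)}
\bigl(\langle w'\rangle_{\varphi(U_j)}-\langle w'\rangle_{\varphi(U)}\bigr).
\end{equation}
By Lemma~\ref{lem:bloch}(2), this gives
$|d_n|\leq C\,\EE[\,|H_{n-1}-H_n|\mid\cD_n]$. Now $H_m,H_{m-1},\dots$ is a
martingale with values in $[1-\eps,1+\eps]$. Its increments are at most
$2\eps$ in modulus, and they are orthogonal. Both claims follow.
\end{proof}

The next lemma shows that a non-resonant level produces variance. It is the
only place where (C3) is used.

\begin{lemma}
\label{lem:variance}
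There are constants $K_1,\eps_0,c_1>0$ such that the following holds for
$\eps\leq\eps_0$ and all large $n$. Suppose that $I\in\cD_{n+K_1}$ contains a
point $t$ such that $n$ is non-resonant for $\Gamma(t)$. Then on $I$
$$
\EE\Bigl(\sum_{n-K_1<j\leq n+K_1}(a_{j-1}-a_j-d_j)\Bigr)^2\geq c_1 .
$$
\end{lemma}

\begin{proof}
Let $t_0\in\ZZ$ be the left endpoint of $I$ and let
$t_0'=\lfloor\varphi(t_0)\rfloor$. By \eqref{eq:bounds} we have
$|\Delta(t)-\Delta(t_0)|\leq C(n+K_1)$. So (C1) gives
$\|\chi_n(\Gamma(t_0))\|>\eta$ for large $n$. By \eqref{eq:mismatch}, we can
apply (C3) to the points
$$
x_1=T^{t_0}y,\quad x_2=T^{t_0}x,\quad x_3=T^{t_0'}y',\quad x_4=T^{t_0'}x'.
$$
We get $J$, $m$ and $r_1,\dots,r_4$ with
\begin{equation}
\label{eq:jump}
\langle F_{x_i}\rangle_{J+r_i}-\langle F_{x_i}\rangle_J=N_m-r_i/\ell .
\end{equation}
Put $J_1=t_0+J$ and $J_2=J_1+\ell N_m$. Both are contained in $I$ if $K_1$ is
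large enough.

We compare $J_1-t_0$ and $\varphi(J_1)-t_0'$ with $J$, and we compare
$J_2-t_0$ and $\varphi(J_2)-t_0'$ with the intervals $J+r_i$. By \eqref{eq:r},
corresponding endpoints differ by at most $C+C\eps N_{n+K}$, which is at most
$C(\eps+2^{-n})|J|$. Lemma~\ref{lem:bloch}(3) and \eqref{eq:jump} give
$$
\Bigl|a(J_2)-a(J_1)+\frac{r_1-r_2-r_3+r_4}{\ell}\Bigr|\leq C\sqrt{\eps+2^{-n}} .
$$

Let $U_i$ be the union of the intervals of $\cD_{n-K_1}$ contained in $J_i$.
By Lemma~\ref{lem:bloch}(3), $|a(U_i)-a(J_i)|\leq C2^{-K_1/2}$. By
\eqref{eq:cut} and Lemma~\ref{lem:bloch}(2), the mean of $a_{n-K_1}$ on $U_i$
differs from $a(U_i)$ by at most $CK_1\eps$. By Lemma~\ref{lem:drift}, the sum
in the statement differs from $a_{n-K_1}-a(I)$ by at most $CK_1\eps$.

We choose $K_1$ large, then $\eps_0$ small, then $n$ large, so that these
errors add up to at most $1/(2\ell)$. Since $r_1-r_2-r_3+r_4$ is a nonzero
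integer, the sum in the statement takes two values which differ by at least
$1/(2\ell)$. Each is taken on a set of probability at least $(2Q)^{-2K_1}$.
\end{proof}

Many non-resonant levels give the mismatch a definite chance to move away from
any prescribed value. For what follows it is essential that the exponent $2/3$
below is smaller than $1$.

\begin{lemma}
\label{lem:escape}
There are constants $\Lambda,c_2>0$ with the following property. Let $\kappa$
be small and put $p=c_2\kappa^{2/3}$. Let $\eps$ be small enough and $b$ large
enough, in terms of $\kappa$. For $z\in\RR$ and $j\geq0$ put
$$
V_j=\min\Bigl(1,\frac{\Lambda^2A^j}{|a_{A^j}-z|^2}\Bigr).
$$
There is a union $E_b$ of intervals of $\cD_{A^{b-1}}$, containing
$\{t:\Gamma(t)\notin\cB_b\}$, such that
$$
\EE[\one_{E_b}V_{b-1}\mid\cD_{A^b}]\leq(1-p)V_b .
$$
\end{lemma}

\begin{proof}
Put $m=A^b$ and $\tau=m-m/A$. We work on one interval $I\in\cD_m$. Define
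$$
M_i=\sum_{m-i<j\leq m}(a_{j-1}-a_j-d_j)\quad(0\leq i\leq\tau),\qquad
Y=a_{m/A}-a_m=M_\tau+D .
$$
The sequence $(M_i)$ is a martingale with increments bounded by $C$. So
$\EE M_\tau^4\leq Cm^2$ by Burkholder's inequality. By Lemma~\ref{lem:drift},
$\EE D^2\leq C\eps^2m$. Hence $\EE Y^2\leq C_1m$ for a constant $C_1$, and we
take $\Lambda^2=16C_1$.

Call an index $0\leq i\leq\tau-2K_1$ \emph{active} at $t$ if the interval of
$\cD_{m-i}$ containing $t$ has a point $t'$ such that the level $m-i-K_1$ is
non-resonant for $\Gamma(t')$. Let $E_b$ be the set of points where at least
$\kappa m/2$ indices are active. If $\Gamma(t)\notin\cB_b$, at least
$\kappa m-2K_1$ indices are active at $t$. So $t\in E_b$ when $b$ is large.

Put $z'=z-a(I)$. Suppose first that $|z'|>\Lambda\sqrt m$, so that
$V_b=\Lambda^2m/z'^2$. We distinguish according to whether $|Y|\geq|z'|/2$ or
not. For $A\geq16$ we get
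$$
\EE V_{b-1}\leq\frac{4C_1m}{z'^2}+\frac{4\Lambda^2m}{Az'^2}\leq\frac{V_b}2 .
$$

Suppose now that $|z'|\leq\Lambda\sqrt m$, so that $V_b=1$. If
$\PP(E_b)\leq1/2$ there is nothing to prove. Assume $\PP(E_b)>1/2$ and put
$$
\rho^2=\frac{c_1\kappa m}{64K_1}.
$$
Let $S$ be the first $i$ with $|M_i|\geq\rho$, or $S=\tau$ if there is none.
Let $S'=\min(S+2K_1,\tau)$. For large $b$ we have $|M_{S'}|\leq2\rho$. The
orthogonality of martingale increments and Lemma~\ref{lem:variance} give
\begin{align*}
4\rho^2\geq\EE M_{S'}^2
&\geq\frac1{2K_1}\sum_{i=0}^{\tau-2K_1}
\EE\bigl[\one_{\{i\leq S\}}(M_{i+2K_1}-M_i)^2\bigr]\\
&\geq\frac{c_1}{2K_1}\,\EE\,\#\{i\leq S:\ i\text{ active}\}
\geq\frac{c_1\kappa m}{4K_1}\,\PP(E_b\cap\{S=\tau\}).
\end{align*}
Thus $\PP(E_b\cap\{S=\tau\})\leq1/4$ and $\PP(S<\tau)\geq1/4$. It follows that
$\EE|M_\tau|\geq\EE|M_S|\geq\rho/4$. Since $|z'|\leq\EE|M_\tau-z'|$, we get
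$\EE|M_\tau-z'|\geq\rho/8$. On the other hand
$\EE|M_\tau-z'|^4\leq Cm^2$. By H\"older's inequality,
$$
\frac\rho8\leq\frac\rho{16}+C\sqrt m\ \PP\bigl(|M_\tau-z'|\geq\rho/16\bigr)^{3/4}.
$$
So this last probability is at least $4p$, for a suitable constant $c_2$. For
small $\eps$ we have $\PP(|D|\geq\rho/32)\leq C\eps^2/\kappa\leq2p$. Hence
$|Y-z'|\geq\rho/32$ with probability at least $2p$. On this event
$V_{b-1}\leq C/(A\kappa)\leq C\kappa\leq1/2$. Therefore
$\EE V_{b-1}\leq1-p$.
\end{proof}

\begin{prop}
\label{prop:target}
Let $\kappa$, $\eps$ and $b$ be as in Lemma~\ref{lem:escape}. Let $b_1>b$,
$I\in\cD_{A^{b_1}}$ and $z\in\ZZ$. The set of $t\in I$ such that
$$
\Delta(t)=z\quad\text{and}\quad\Gamma(t)\notin\cB_j\ \text{ for }b<j\leq b_1
$$
has measure at most $CA^b(1-p)^{b_1-b}|I|$.
\end{prop}

\begin{proof}
By repeated use of Lemma~\ref{lem:escape}, the mean on $I$ of
$\one_{E_{b_1}}\cdots\one_{E_{b+1}}V_b$ is at most $(1-p)^{b_1-b}$. On the set
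under consideration all the indicators are equal to $1$. Moreover
$|a_{A^b}-z|\leq CA^b$ there by \eqref{eq:bounds}, so that $V_b\geq cA^{-b}$.
\end{proof}

We can now combine the thinness of $\cB_b$ with this estimate.

\begin{theo}
\label{th:main}
Let $(X,T,\mu)$ have an admissible clock. There are a finite partition $\cP$
of $X$ and constants $\delta,C'>0$ such that, for the map $T\times T$ and the
partition $\cP\times\cP$,
$$
\mu\otimes\mu\,\bigl\{(x,y):\ \bar f_L\bigl((x,y),(x',y')\bigr)<\delta\bigr\}
\leq\frac{C'}{\sqrt{\log L}}
$$
for all $L\geq2$ and all $(x',y')$. In particular, if $T$ is weakly mixing and
has zero entropy, then $T\times T$ is ergodic and is not loosely Bernoulli.
\end{theo}

\begin{proof}
As $\kappa\to0$, the number $\vartheta$ is of order $\kappa\log(1/\kappa)$,
while $p/\log A$ is of order $\kappa^{2/3}/\log(1/\kappa)$. So we can fix
$\kappa$ such that Lemma~\ref{lem:escape} applies and
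\begin{equation}
\label{eq:kappa}
\vartheta<\frac p{4\log A},\qquad\vartheta<\frac{\log2}4 .
\end{equation}
We then fix $\eps$ as in Lemma~\ref{lem:escape} and put $\delta=\eps/10$. Let
$b_0$ be a large integer, specified below independently of $L$. Let $\cP$ be a
finite partition such that each function $\chi_n\circ g$, $1\leq n\leq A^{b_0}$,
varies by at most $\eta$ on each atom.

We may assume that $L$ is large. Let $n_L$ be the largest $n$ with
$N_n\leq L$; it is of order $\log L$. If $|\varphi-\mathrm{id}|\leq L$, then
Lemma~\ref{lem:bloch}(1) gives $|\Delta|\leq C_0n_L$ on $[0,L]$, for a
constant $C_0$. Let $G_L$ be the set of $\gamma\in G$ such that
$\gamma+z\alpha\in\cB_b$ for some integer $|z|\leq C_0n_L$ and some $b$ with
$2^{A^b/2}>n_L$. By Lemma~\ref{lem:count} and \eqref{eq:kappa},
$$
m_G(G_L)\leq Cn_L\sum_{b:\ 2^{A^b/2}>n_L}2^{-3A^b/4}\leq Cn_L^{-1/2}.
$$
For fixed $x,x',y'$, the law of $\gamma=g(y)-g(x)-g(y')+g(x')$ has a bounded
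density. It is therefore enough to prove that $\gamma\in G_L$ whenever
$\bar f_L((x,y),(x',y'))<\delta$.

Suppose that $\bar f_L((x,y),(x',y'))<\delta$ and $\gamma\notin G_L$. Let
$\varphi$ be given by Lemma~\ref{lem:timechange}. By \eqref{eq:mismatch} and
the choice of $\cP$, there is a set $W\subset[0,L)$ of measure at least $L/2$
such that, for $t\in W$, every level $n\leq A^{b_0}$ is resonant for
$\Gamma(t)$. In particular $\Gamma(t)\in\cB_{b_0}$ for $t\in W$.

Since $\gamma\notin G_L$, for each $t\in W$ there is a largest $b\geq b_0$ with
$\Gamma(t)\in\cB_b$, and it satisfies $2^{A^b/2}\leq n_L$. Let $W_b$ be the
set of $t\in W$ giving the value $b$. To estimate its measure, put $m=A^b$ and
let $b_1$ be the largest integer with $A^{b_1}\leq2^{m/2}$. When $b_0$ is
large we have
$$
b_1-b\geq\frac m{4\log A}.
$$
Since $A^{b_1}\leq n_L$, the intervals of $\cD_{A^{b_1}}$ have length at most
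$L$. Those which meet $[0,L)$ have total length at most $2L$. On one of them,
by \eqref{eq:bounds}, the values of $\Delta$ lie in an interval of length
$CA^{b_1}\leq CN_m$. By Lemma~\ref{lem:count}, at most $Ce^{\vartheta m}$ of
these values $z$ satisfy $\gamma+z\alpha\in\cB_b$. We apply
Proposition~\ref{prop:target} to each of them and obtain
$$
|W_b|\leq CL\,A^b\exp\Bigl(\Bigl(\vartheta-\frac p{4\log A}\Bigr)A^b\Bigr).
$$
By \eqref{eq:kappa}, the sum of these bounds over $b\geq b_0$ is less than
$L/2$ if $b_0$ is large enough. This contradicts $|W|\geq L/2$.
\end{proof}

\section{Examples}
\label{sec:examples}

We construct admissible clocks for two families. The systems in both have
finite rank, hence zero entropy.

\subsection{Example 1: Chacon's map and bounded rank one systems}

Let $q_n\geq2$ and $s_{n,1},\dots,s_{n,q_n-1}\geq0$, for $n\geq0$, be integers
with a common bound. They define the words
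$$
B_0=0,\qquad B_{n+1}=B_n1^{s_{n,1}}B_n\cdots1^{s_{n,q_n-1}}B_n ,
$$
and a \emph{rank one system with bounded parameters}. Chacon's map corresponds
to $B_{n+1}=B_nB_n1B_n$, and it is weakly mixing \cite{Ch,Fer}. If the set of
values $\{s_{n,i}:1\leq i<q_n\}$ does not depend on $n$, the associated
subshift is linearly recurrent. Indeed, every word not longer than $B_n$
occurs in some $B_n1^{s_{n,i}}B_n$, hence in $B_{n+1}$.

We use the usual model of the system as a tower over an odometer. Put
$N_n=q_0\cdots q_{n-1}$ and $G=\varprojlim\ZZ/N_n\ZZ$. Write $\gamma\in G$ as
$\sum\gamma_nN_n$ with digits $0\leq\gamma_n<q_n$. For $\gamma\notin\ZZ$ put
$s(\gamma)=s_{n,\gamma_n+1}$, where $n$ is the first index with
$\gamma_n\neq q_n-1$. Then
$$
X=\{(\gamma,j):\ \gamma\in G\setminus\ZZ,\ 0\leq j\leq s(\gamma)\}.
$$
The map $T$ sends $(\gamma,j)$ to $(\gamma,j+1)$ if $j<s(\gamma)$, and to
$(\gamma+1,0)$ otherwise.

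\begin{prop}
\label{prop:rankone}
Suppose that for every $n$ the numbers $s_{n,1},\dots,s_{n,q_n-1}$ are not all
equal. Then $g(\gamma,j)=\gamma$ defines an admissible clock.
\end{prop}

\begin{proof}
We take $\alpha=1$, $\chi_n(\gamma)=\gamma/N_n$ and $\ell=1+\int s\,dm_G$.
Condition (C1) is clear.

An \emph{$n$-cell} of $x$ is a maximal time interval on which the digits of
$g(T^{\lfloor t\rfloor}x)$ of index at least $n$ are constant. Let $h_n$ be the
length of $B_n$. During the first $h_n$ units of a cell, the residue of $g$
modulo $N_n$ runs through $0,\dots,N_n-1$, at times which are the same for all
cells. The cell then lasts a bounded number $\sigma$ of further units, which
we call its \emph{excess}. If the digit $\gamma_n$ on the cell is not $q_n-1$,
the excess is $s_{n,\gamma_n+1}$. Otherwise it is the excess of the
$(n+1)$-cell containing it. If $t$ lies in the first $h_n$ units of a cell
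with excess $\sigma$, then
\begin{equation}
\label{eq:cell}
u_x(t+h_n+\sigma)=u_x(t)+N_n .
\end{equation}
The mean length of a cell is $\ell N_n$, so $|h_n-\ell N_n|\leq C$. This gives
(C2).

To prove (C3), let $x_1,\dots,x_4$ satisfy its hypothesis. We may assume
$\eta<1/2$. Let $t_i\leq0$ be the beginning of the $n$-cell of $x_i$
containing $0$, and let $\pi_i=t_i/(\ell N_n)\in\RR/\ZZ$. By
Lemma~\ref{lem:bloch}(1), $\chi_n(g(x_i))=-\pi_i+O(n/N_n)$. So for large $n$,
$$
\|\pi_1-\pi_2-\pi_3+\pi_4\|>\eta/2 .
$$
Join $i$ and $i'$ when $\|\pi_i-\pi_{i'}\|\leq\eta/12$, and consider the
connected classes. Give the indices $1,2,3,4$ the signs $+,-,-,+$. If every
class had as many plus as minus signs, the inequality above would fail. Hence
there is a class $S$ which consists either of one index or of two indices with
the same sign.

Over any bounded number of cells, the cells of $x_i$ begin at the times
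$t_i+j\ell N_n+O(1)$. So once in every period $\ell N_n$, the orbits indexed by
$S$ each enter a new cell at nearly the same time. Just before and just after
this passage there are intervals of length $\eta\ell N_n/40$ on which
\eqref{eq:cell} holds for all four orbits, with constant excesses
$\sigma_1,\dots,\sigma_4$. Between these two intervals only the orbits indexed
by $S$ change cell. Number their cells in accordance with the passages, and
let $\psi(j)$ be the sum over $i\in S$ of the excess of the $j$-th cell of
$x_i$. Across the passage from $j$ to $j+1$, the quantity
$\sigma_1-\sigma_2-\sigma_3+\sigma_4$ changes by $\pm(\psi(j+1)-\psi(j))$.

We claim that $\psi$ is not constant on any $2q_nq_{n+1}$ consecutive
integers. Suppose that $S$ has one element, or that its two orbits have the
same digit $\gamma_n$ on their $j$-th cells. Then $\psi$ takes all the values
$\#S\cdot s_{n,d}$, $1\leq d<q_n$. Otherwise, consider those $j$ for which the
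digit of the first orbit is $q_n-1$. For these $j$ the excess of the second
orbit is constant, while that of the first takes all the values $s_{n+1,d}$.
This proves the claim.

Thus $\sigma_1-\sigma_2-\sigma_3+\sigma_4\neq0$ on one of the intervals above,
contained in $[0,CN_n]$. Condition (C3) follows, with $m=n$ and
$r_i=h_n+\sigma_i$.
\end{proof}

Recall that $T$ is \emph{rigid} if $T^{k}$ tends to the identity, in the strong
operator topology, along some sequence $k\to\infty$.

\begin{coro}
The Cartesian square of Chacon's map is not loosely Bernoulli. The same holds
for every weakly mixing rank one system with bounded parameters which is not
rigid.
\end{coro}

\begin{proof}
Proposition~\ref{prop:rankone} and Theorem~\ref{th:main} apply directly to
Chacon's map. For the second statement, suppose that for every $r$ there is
$n$ such that all the gaps between consecutive copies of $B_n$ in $B_{n+r}$
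have the same length $s$. Discarding the first half of these $r$ steps, we can
take $n\to\infty$ with $r$. Then $T^{h_n+s}$ tends to the identity, and $T$ is
rigid. So for a system which is not rigid there is $r$ for which this never
happens. Grouping the steps of the construction $r$ by $r$, we obtain bounded
parameters which satisfy the hypothesis of Proposition~\ref{prop:rankone}.
\end{proof}

The higher Cartesian powers of these systems are not loosely Bernoulli either,
since they have the square as a factor.

\subsection{Example 2: Three-interval exchanges}

Let $\alpha,\beta\in(0,1)$ satisfy
\begin{equation}
\label{eq:dioph}
\inf_{j\neq0}|j|\,\|j\alpha\|>0,\qquad
\inf_{j\in\ZZ}(|j|+1)\|j\alpha-2\beta\|>0 .
\end{equation}
For instance, $\alpha$ can be any number with bounded partial quotients and
$\beta$ any rational number other than $1/2$. Let $T$ be the first return map
to $X=[0,\beta)$ of the rotation by $\alpha$ on $G=\RR/\ZZ$. It is an exchange
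of three intervals, of the kind which motivates \cite[Example 2]{CDHM}.

We use two standard properties of $\alpha$. First, successive visits of an
orbit to an interval of length $\omega$ are separated by at least $c/\omega$
and at most $C/\omega$ steps. Second, if $q$ is the denominator of a
convergent, any $q$ consecutive points of an orbit include $q\beta$ points of
$X$, up to an error of at most $2$ (the Denjoy--Koksma inequality).

By \eqref{eq:dioph}, the points $j\alpha$ and $\beta+j\alpha$ with $|j|\leq n$
are $c/n$-separated. With the first property, this shows that the natural
coding of $T$ is linearly recurrent. Linearly recurrent three-interval
exchanges have minimal self-joinings \cite{FHZ}, so $T$ is weakly mixing.

\begin{prop}
\label{prop:iet}
Under \eqref{eq:dioph}, the inclusion $g:X\to G$ defines an admissible clock.
\end{prop}

\begin{proof}
Here $v$ is the return time to $X$. We take $\ell=\beta$, we let $N_n$ be the
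denominator of the convergent of $\alpha$ of index $2n$, and we put
$\chi_n(\gamma)=N_n\gamma$. Then (C1) holds, and (C2) follows from the
Denjoy--Koksma inequality.

For (C3) we use the following translation invariant distance on $G$, written
as the distance to $0$:
$$
d(\gamma)=\min_{j\in\ZZ}\Bigl(\frac{|j|}{N_n}+N_n\|\gamma-j\alpha\|\Bigr).
$$
We have $\|\chi_n(\gamma)\|\leq d(\gamma)$. By \eqref{eq:dioph},
$d(2\beta)\geq c_3$ for a constant $c_3>0$ independent of $n$. Fix
$0<\zeta<\min(\eta,c_3)/2$. Then $d(2\beta)>2\zeta$ and $d(\beta)>\zeta$.

Let $m=n+K_0$, with $K_0$ to be chosen. The rotation by $N_m\alpha$ is a
rotation by some $\omega>0$ of order $1/N_m$. Put $E=[-\omega,0)$, and let
$R(\gamma)$ be the number of $0\leq j<N_m$ with $\gamma+j\alpha\in X$. Then
\begin{equation}
\label{eq:R}
R(\gamma+\alpha)-R(\gamma)=\one_E(\gamma)-\one_{E+\beta}(\gamma).
\end{equation}
Moreover, if $T^kx\notin E+\beta$, then $T^kx+N_m\alpha\in X$, and so
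\begin{equation}
\label{eq:return}
u_x\bigl(k+R(T^kx)\bigr)=u_x(k)+N_m .
\end{equation}

Let $x_1,\dots,x_4\in X$. For $1\leq i\leq4$ and $\xi\in\{0,\beta\}$, an
\emph{event} of type $(i,\xi)$ is an integer $j\geq0$ with
$x_i+j\alpha\in E+\xi$. Its \emph{date} is $\beta j$. There are constants
$C_2,C_3$, independent of $K_0$, such that every type has an event dated in
$[C_2N_m,2C_2N_m]$, and at most $C_3$ events are dated in $[0,3C_2N_m]$.

For $0\leq k\leq3C_2N_m$, Lemma~\ref{lem:bloch}(1) gives
$\beta u_{x_i}(k)=k+O(m)$. Consider
$$
\Sigma(k)=R(T^kx_1)-R(T^kx_2)-R(T^kx_3)+R(T^kx_4).
$$
Outside $O(m)$-neighborhoods of the dates, the four terms are locally constant
and \eqref{eq:return} holds for the four points. By \eqref{eq:R}, events of
the types $(1,0)$, $(4,0)$, $(2,\beta)$, $(3,\beta)$ increase $\Sigma$ by one.
Events of the other four types decrease it by one.

Let $\theta>0$ be small, and join two events when their dates differ by at
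most $\theta N_m$. The connected class of an event dated in
$[C_2N_m,2C_2N_m]$ has diameter at most $C_3\theta N_m$. On each side of it
there is an interval of length $\theta N_m$ without dates. If $\Sigma\neq0$ on
the middle third of such an interval, then the conclusion of (C3) holds, with
$K$ depending only on $K_0$ and $\theta$. So suppose that this never happens.
Then each of these classes contains events of both signs.

If two events $j$, $j'$ of types $(i,\xi)$, $(i',\xi')$ belong to one of these
classes, then $(x_i-\xi)-(x_{i'}-\xi')$ is within $\omega$ of $(j'-j)\alpha$.
Hence
$$
d\bigl((x_i-\xi)-(x_{i'}-\xi')\bigr)\leq\frac{C_3\theta N_m}{\beta N_n}+N_n\omega .
$$
We choose $K_0$ large and then $\theta$ small, so that this is at most $\zeta$
for all large $n$. Call two points \emph{close} if their distance is at most
$\zeta$. We have shown that every point of each of the two sets
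$$
\{x_1,\ x_4,\ x_2-\beta,\ x_3-\beta\},\qquad
\{x_2,\ x_3,\ x_1-\beta,\ x_4-\beta\}
$$
is close to a point of the other.

Suppose that $x_1$ is close neither to $x_2$ nor to $x_3$. As $d(\beta)>\zeta$,
the point $x_1$ must be close to $x_4-\beta$, and $x_1-\beta$ must be close to
$x_4$. This gives $d(2\beta)\leq2\zeta$, which is false. By symmetry, each of
$x_1,x_4$ is close to one of $x_2,x_3$, and conversely. So $\{x_1,x_4\}$ can be
paired with $\{x_2,x_3\}$ by close pairs. It follows that
$\|\chi_n(x_1-x_2-x_3+x_4)\|\leq2\zeta<\eta$, and the hypothesis of (C3) is
not satisfied. This proves (C3).
\end{proof}

From Proposition~\ref{prop:iet} and Theorem~\ref{th:main} we obtain:

\begin{coro}
If $\alpha$ and $\beta$ satisfy \eqref{eq:dioph}, the Cartesian square of the
three-interval exchange $T$ is ergodic and is not loosely Bernoulli.
\end{coro}

\section{Questions}

Is there a weakly mixing linearly recurrent system, or a weakly mixing
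primitive substitution, whose square is loosely Bernoulli? Three cases are not
covered by our results. The first is that of rigid rank one systems with
bounded parameters, where the levels producing variance can be very sparse.
The second is that of linearly recurrent three-interval exchanges for which the
condition on $2\beta$ fails, where the proof of (C3) breaks down. The third is
that of substitutions whose discrepancy grows polynomially, for which (C2) is
not available. Finally, are the Cartesian powers of Chacon's map pairwise
inequivalent in the sense of Kakutani?

\end{document}
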